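\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[text={170mm,250mm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
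\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title{Mixing for Nonlinear Wave and Schr\"odinger Equations\\ under Finite-Rank Heat Baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider defocusing polynomial wave and Schr\"odinger equations on $\T^d$, $d\in\{1,2\}$, Wick ordered in dimension two, with finitely many degrees of freedom coupled to a heat bath. Neither noise nor damping acts on the other modes, and there is no ultraviolet cutoff. We prove that the Gibbs measure is mixing at every coupling strength. For the wave equation the bath is of Langevin type and may run on the clock of any subordinator. One degree of freedom suffices on the circle, and three suffice on $\T^2$. For the Schr\"odinger equation of any odd degree, it suffices to resample $d+1$ Fourier modes at Poisson times. The proof rests on an observability theorem for the Liouville equation: a bounded solution that never depends on the coupled modes is constant. For the two-dimensional Schr\"odinger equation the required commutator estimate is critical, and we close it by a cutoff in time frequency and a normal form.
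\end{abstract}

\section{Introduction}

This paper deals with the nonlinear wave equation on the torus $\T^d$, $d\in\{1,2\}$, in contact with a heat bath of finite rank,
\begin{equation}\label{eq:wave}
\partial_t^2u+(1-\Delta)u+\wick{P'(u)}=-\gamma\,\Pi_E\partial_tu+\sqrt{2\gamma}\,\dot W .
\end{equation}
Here $P$ is a polynomial of even degree $n\ge4$ with positive leading coefficient, the colons denote Wick ordering, and $\gamma>0$. The operator $\Pi_E$ is the orthogonal projection onto a finite-dimensional space $E$ of trigonometric polynomials, and $W$ is a Brownian motion in $E$. We also let the bath run on the clock of a subordinator $S$. Equation \eqref{eq:wave} is the case $S_t=\gamma t$, and a driftless $S$ gives pure-jump forcing. Our second model is the Schr\"odinger equation
\begin{equation}\label{eq:nls}
i\partial_tu=(1-\Delta)u+\wick{|u|^{n-2}u},\qquad n\ge4\text{ even},
\end{equation}
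where the Wick ordering is omitted if $d=1$. Its bath acts at the times of a Poisson process of rate $\gamma$. At each such time, the Fourier coefficients with indices in a finite set $K$ are resampled from their conditional Gibbs law.

Both dynamics preserve the Gibbs measure $\mu$. The question is whether $\mu$ is ergodic, and whether the field returns to it. All but finitely many modes can exchange heat with the bath only through the nonlinearity. For a linear equation their actions are conserved, and the answer is no. We show that the answer is yes for \eqref{eq:wave} and \eqref{eq:nls}.

Invariant Gibbs measures for these equations have been studied since \cite{LRS,B94,B96}; see \cite{OT2,DNY} for general powers in dimension two. Their ergodicity has been proved when the bath acts on every mode. Carlen, Fr\"ohlich and Lebowitz \cite{CFL} obtained exponential relaxation for a focusing Schr\"odinger equation on the circle. Tolomeo \cite{T1,T2} treated damped wave equations with space-time white noise, including the hyperbolic $P(\Phi)_2$ model. Rey-Bellet and Thomas \cite{RBT} coupled the cubic wave equation on the circle to finitely many reservoirs and proved that the Gibbs state is invariant. Ergodicity with such weak couplings was then studied for systems with an ultraviolet cutoff \cite{WT,BFL}. To our knowledge it has remained open without a cutoff, even for a cubic equation on the circle. Mixing is known for dispersive equations with very degenerate noise \cite{CXZ,LL,LLS}, but there the damping has infinite rank and stabilizes the whole linear equation.

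One step of our proof resembles the observability argument of Zhang and Huang \cite[Section~4.3]{ZH} for a strongly damped wave equation with subordinated noise on finitely many velocities; see also \cite{PZZ}. They take a direction on which the Malliavin covariance vanishes. Its pairing with the forced velocities then vanishes on a whole time interval, and differentiation in time shows that it is orthogonal to the corresponding displacements too. We work with densities over phase space instead of tangent directions, and iterate brackets through the nonlinearity. No theorem of \cite{ZH} is used.

Two obstacles are new. First, \cite{ZH} follows \cite{HM} in using dissipation to contract the high modes, and here they are not damped at all. Second, the densities are only bounded and measurable, while the nonlinear vector field need not take values in the Cameron--Martin space. Lie brackets therefore require a commutator estimate of the kind found in \cite{DL,CET}. For \eqref{eq:nls} on $\T^2$, truncating the potential energy at frequency $N$ makes an error of order $N^{-1}$, and the time derivative of the truncation is of order $N$, both up to logarithms. The direct bound on their product does not tend to zero.

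The argument has three steps. An energy inequality shows, as in LaSalle's principle, that every long-time limit of the density solves the Liouville equation and does not depend on the coupled modes. We then remove the Gibbs weight from this equation, using a well-chosen cutoff in time frequency and a normal form. Finally, we translate along the coupled modes and extract the leading coefficient, which gives new directions on which the limit does not depend. The last step adapts the saturation method of control theory \cite{AS,GHHM}. Brackets were used earlier to identify stationary states of infinite particle systems with noise throughout the bulk \cite{FFL,LO}.

In the statements below, $Z_t$ is the state at time $t$, and $\E_\mu$ is the expectation when $Z_0$ has law $\mu$. The processes are constructed in Section~\ref{sec:wp}.

\begin{theorem}[Wave equation]\label{thm:wave}
Let $d\in\{1,2\}$, let $P$ have even degree at least four and positive leading coefficient, and let $S$ be any subordinator that is not identically zero. Suppose that $E$ satisfies Assumption~\ref{ass:bath}. Then
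\begin{equation}\label{eq:mixing}
\lim_{t\to\infty}\E_\mu[f(Z_0)g(Z_t)]=\mu(f)\mu(g),\qquad f,g\in L^2(\mu).
\end{equation}
In particular, this holds for \eqref{eq:wave} with any $\gamma>0$ and
\begin{align*}
E&=\operatorname{span}\{2+\cos x\}&&(d=1),\\
E&=\operatorname{span}\{2+\sin x_1,\ (2+\cos x_1)\cos x_2,\ (2+\cos x_1)\sin x_2\}&&(d=2),
\end{align*}
and also when $E$ is spanned by the $2d+1$ lowest real Fourier modes.
\end{theorem}

\begin{theorem}[Schr\"odinger equation]\label{thm:nls}
Let $d\in\{1,2\}$, let $n\ge4$ be even, and let $\gamma>0$. If $K\subset\Z^d$ is finite and $K-K$ generates $\Z^d$, then \eqref{eq:mixing} holds for \eqref{eq:nls} with resampling of the modes in $K$. In particular, $d+1$ modes suffice.
\end{theorem}

\begin{corollary}[Return to equilibrium]\label{cor:return}
In the setting of either theorem, the following hold.
\begin{enumerate}
\item[(i)] If the law of $Z_0$ is absolutely continuous with respect to $\mu$, then $\mathbb P(Z_t\in\Gamma)\to\mu(\Gamma)$ for every Borel set $\Gamma$. Hence $\mu$ is the only invariant law in this class.
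\item[(ii)] Let $g\in L^1(\mu)$. For $\mu$-almost every initial state, $T^{-1}\int_0^Tg(Z_t)\dd t\to\mu(g)$ almost surely.
\item[(iii)] For $\mu$-almost every initial state, the Ces\`aro averages of the laws of $Z_t$ converge weakly to $\mu$.
\end{enumerate}
\end{corollary}

No smallness of the nonlinearity or of the coupling is required. On the circle the number of modes is optimal in both theorems, since Proposition~\ref{prop:one-mode} shows that one mode is not enough for \eqref{eq:nls}. Theorem~\ref{thm:nls} includes the cubic equation on the circle, which is completely integrable without the bath.

The results are qualitative. We obtain no rate of mixing, and we make no assertion about invariant measures singular to $\mu$ or about dimension three. With a bath on every mode, \cite{CFL} gives a rate and \cite{T1,T2} give uniqueness in larger classes.

Section~\ref{sec:setting} puts the two equations in a common form and constructs the dynamics. Section~\ref{sec:dissipation} derives the limiting Liouville equation, and Section~\ref{sec:weight} contains the commutator estimate. The observability theorem is proved in Section~\ref{sec:obs}. Section~\ref{sec:mixing} deduces the main results and treats the case of a single mode.

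\section{Functional setting, assumptions, and heat baths}\label{sec:setting}

We refer to the wave equation as case (W) and to the Schr\"odinger equation as case (S). Integrals over $\T^d=(\R/2\pi\Z)^d$ are normalized. Constants $C$ never depend on the truncation parameters.

\subsection{Phase space and Gaussian measure}

Let $A=1-\Delta$, $e_k=e^{ik\cdot x}$ and $\langle k\rangle^2=1+|k|^2$. For real $N\ge1$, let $\Pi_N$ be the projection onto the frequencies $\langle k\rangle\le N$, and put $u_N=\Pi_Nu$. Set
\[
\begin{array}{lllll}
\text{(W)}&\HH=L^2(\T^d;\R)^2,&z=(u,v),&Q(u,v)=(Au,v),&J(u,v)=(v,-u),\\[2pt]
\text{(S)}&\HH=L^2(\T^d;\mathbb C),&z=u,&Q=2A,&J=-i/2.
\end{array}
\]
In both cases $\HH$ is regarded as a real Hilbert space, and $J$ is bounded and antisymmetric. Let $\HH_N=\Pi_N\HH$, and let $\cT=\bigcup_N\HH_N$ be the space of trigonometric polynomials. The state space $\cX$ is the completion of $\HH$ in the $H^{-2}$ norm.

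Let $\mu_0$ be the centered Gaussian measure on $\cX$ with covariance $Q^{-1}$. It is invariant under the linear flow $e^{tJQ}$. We write $\E_0$ for its expectation, $\|\cdot\|_p$ for the norm of $L^p(\mu_0)$, and $\cF_N=\sigma(\Pi_Nz)$. The Cameron--Martin formula reads
\begin{equation}\label{eq:CM}
\E_0[\phi]=\E_0\bigl[\phi(z+a)\,e^{-\langle Qa,z\rangle-\langle Qa,a\rangle/2}\bigr],\qquad a\in\cT .
\end{equation}
Let $\cC$ be the algebra of functions $g(\Pi_Nz)$, where $N$ is arbitrary and $g$ is smooth, with $g$ and all its derivatives of polynomial growth. Gradients are taken in $\HH$. For $G,G'\in\cC$ put
\[
L_0G=\langle\nabla G,JQz\rangle,\qquad \{G,G'\}=\langle\nabla G,J\nabla G'\rangle=-\partial_{J\nabla G}G'.
\]

We write $Y_N=\cO(N^\alpha)$ if $\|Y_N\|_p\le C_{p,\eps}N^{\alpha+\eps}$ for all $p<\infty$, all $\eps>0$ and all large $N$. By H\"older's inequality, the exponents add under products. Suppose that $Y$ is a polynomial of degree at most $m$, or an $L^2$ limit of such polynomials, with values in $\R$ or $\HH$. Hypercontractivity \cite[Chapters~5 and~6]{Janson} gives
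\begin{equation}\label{eq:hyper}
\|Y\|_p\le C_{p,m}\|Y\|_2,\qquad \mu_0(|Y|>y\|Y\|_2)\le C_me^{-c_my^{2/m}}.
\end{equation}
For such $Y_N$ of bounded degree, it is therefore enough to check $\cO(N^\alpha)$ with $p=2$.

For $F\in L^\infty(\mu_0)$, let
\[
\cI(F)=\{h\in D(Q^{1/2}):\ F(\cdot+sh)=F\text{ a.e. for every }s\in\R\}.
\]

\begin{lemma}\label{lem:translation}
The set $\cI(F)$ is a closed subspace of $D(Q^{1/2})$. An element $h\in\cT$ belongs to it if and only if
\begin{equation}\label{eq:criterion}
\E_0\bigl[F\,(\partial_hG-\langle Qh,z\rangle G)\bigr]=0\qquad\text{for all }G\in\cC .
\end{equation}
If $\cT\subset\cI(F)$, then $F$ is constant.
\end{lemma}

\begin{proof}
The measure $\mu_0$ is quasi-invariant under $D(Q^{1/2})$, and $h\mapsto F(\cdot+h)$ is continuous from this space to $L^1(\mu_0)$; see \cite[Section~2.4]{Bog}. This gives the first assertion. If $h\in\cT\cap\cI(F)$, apply \eqref{eq:CM} with $\phi=FG$ and $a=sh$, and differentiate at $s=0$ to get \eqref{eq:criterion}.

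Conversely, assume \eqref{eq:criterion}, let $h\in\HH_N$, and put $F_N=\E_0[F|\cF_N]$. Take for $G$ an element of $C_c^\infty(\HH_N)$ divided by the Gaussian density. Then $\partial_hF_N=0$ in distributions on $\HH_N$. Since $F_N\to F$ almost everywhere, $h\in\cI(F)$. If this holds for every $h\in\cT$, each $F_N$ is constant, and so is $F$.
\end{proof}

\subsection{The nonlinearity and the Gibbs measure}

Let $c_N\le C\log(2N)$ be the variance of each real component of $u_N(x)$ under $\mu_0$. For a polynomial $p$ on $\R$, or on $\mathbb C=\R^2$, put $p_N=e^{-c_N\Delta/2}p$, with $\Delta$ acting on the variable of $p$. This operation commutes with derivatives and translations, and $p_N(u_N(x))$ is a martingale in $N$. The limit of $p_N(u_N)$ as a distribution is $\wick{p(u)}$. When $d=1$, the numbers $c_N$ converge, and Wick ordering only changes coefficients of lower order.

In case (W), $P$ is as in \eqref{eq:wave}. In case (S) with $d=2$, put $P(u)=\frac2n|u|^n$. In case (S) with $d=1$, let $P$ be the polynomial in $|u|^2$ for which $\wick{P(u)}=\frac2n|u|^n$. Define
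\[
V_N(z)=\int_{\T^d}P_N(u_N)\dd x .
\]
The following facts are classical \cite{Simon,OT1}. For $h\in\cT$, the limits $V=\lim V_N$ and $\partial_hV=\lim\partial_hV_N$ exist in every $L^p(\mu_0)$, $p<\infty$. Moreover $V_N=\E_0[V|\cF_N]$, and $e^{-V_N}\to e^{-V}$ in every such $L^p(\mu_0)$. The Gibbs measure and its truncations are the probability measures
\[
\mu\propto e^{-V}\mu_0,\qquad \mu^N\propto e^{-V_N}\mu_0 .
\]
They are equivalent to $\mu_0$, and $\mu^N\to\mu$ in total variation. Without the bath, both equations read $\partial_tz=J(Qz+\nabla V)$. The corresponding Liouville operator is
\[
LG=L_0G+\{G,V\},\qquad \{G,V\}=-\partial_{J\nabla G}V,\qquad G\in\cC .
\]
For $a\in\cT$, and $N$ so large that $a\in\HH_N$, we also use
\[
V^a(z)=V(z+a)+\langle Qa,z\rangle,\qquad V_N^a(z)=V_N(z+a)+\langle Qa,z\rangle,\qquad L^a=L_0+\{\,\cdot\,,V^a\}.
\]
By \eqref{eq:CM} and H\"older's inequality, $e^{-V^a}\in L^p(\mu_0)$ for every $p<\infty$.

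\begin{lemma}\label{lem:potential}
Fix $a\in\cT$. Then $\nabla V_N^a=\cO(1)$ and $V^a-V_N^a=\cO(N^{-1})$. If $\xi_N:\HH_N\to\HH_N$ are polynomial maps of bounded degree with $\xi_N=\cO(N^\alpha)$, then
\[
\partial_{\xi_N}(V^a-V_N^a)=\cO(N^{\alpha-1}).
\]
\end{lemma}

\begin{proof}
Let $a_1$ be the $u$-component of $a$, and let $p$ be a fixed polynomial. Each moment of $p_M(u_M(x)+a_1(x))$ is bounded by a power of $\log(2M)$, uniformly in $x$. As a function of $x$, this is a trigonometric polynomial of degree at most $CM$. Bernstein's inequality $\|\cdot\|_{L^\infty_x}\le CM^{d/q}\|\cdot\|_{L^q_x}$ with $q$ large gives
\begin{equation}\label{eq:sup}
\|p_M(u_M+a_1)\|_{L^\infty_x}=\cO(M^0).
\end{equation}
The gradient $\nabla V_N^a-Qa$ has only a $u$-component, equal to $\Pi_N\nabla P_N(u_N+a_1)$. The first bound follows.

Let $M\ge N$. The real coordinates of $u$ with $\langle k\rangle>M$ have variance at most $M^{-2}$. For a polynomial $X$ in $u_{2M}$ and $\Pi_Nz$, the Gaussian Poincar\'e inequality conditional on $\cF_M$ therefore gives
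\[
\|X-\E_0[X|\cF_M]\|_2\le M^{-1}\|(I-\Pi_M)\nabla X\|_2 .
\]
With $X=V_{2M}^a$ we get $\|V^a_{2M}-V^a_M\|_2\le C_\eps M^{-1+\eps}$. With $X=\partial_{\xi_N}V_{2M}^a$ we have $\E_0[X|\cF_M]=\partial_{\xi_N}V_M^a$. Since $\xi_N$ does not depend on the high modes,
\[
\|(I-\Pi_M)\nabla X\|_\HH\le\|D^2P_{2M}(u_{2M}+a_1)\|_{L^\infty_x}\|\xi_N\|_\HH .
\]
By \eqref{eq:sup}, $\|\partial_{\xi_N}(V^a_{2M}-V^a_M)\|_2\le C_\eps M^{-1+\eps}N^{\alpha+\eps}$. Sum over $M=2^jN$, $j\ge0$, and use \eqref{eq:hyper}.
\end{proof}

\subsection{Finite-rank heat baths}

\begin{assumption}\label{ass:bath}
In case (W), $E$ is a finite-dimensional space of real trigonometric polynomials, and one of the following holds:
\begin{enumerate}
\item[(a)] $E$ separates the points of $\T^d$ and contains a strictly positive function;
\item[(b)] $d=1$ and $2+\cos x\in E$.
\end{enumerate}
In case (S), $K\subset\Z^d$ is finite and $K-K$ generates the group $\Z^d$.
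\end{assumption}

The bath space $\BB\subset\cT$ is $\{0\}\times E$ in case (W), and the complex span of $\{e_k:k\in K\}$ in case (S). Let $\cM$ be the conditional expectation under $\mu$ given the component of $z$ orthogonal to $\BB$. For bounded $F$,
\begin{equation}\label{eq:M-invariant}
\cM F=F\quad\Longrightarrow\quad\BB\subset\cI(F).
\end{equation}

In case (S), the resampling kernel is $\cM$, and we put $\cD=\gamma(I-\cM)$.

In case (W), let $S$ be a subordinator independent of $W$, with $\E e^{-yS_t}=e^{-t\psi(y)}$. The function $\psi$ is concave and increasing, with $\psi(0)=0<\psi(1)$. Put $O_r=\sqrt2\int_0^re^{-(r-r')}\dd W_{r'}$. The equation is $\partial_tu=v$ together with
\begin{equation}\label{eq:clock}
v(t)=e^{-S_t\Pi_E}v(0)-\int_0^te^{-(S_t-S_s)\Pi_E}\bigl(Au+\wick{P'(u)}\bigr)(s)\dd s+O_{S_t}.
\end{equation}
For $S_t=\gamma t$ this is \eqref{eq:wave}. A jump of $S$ of size $r$ replaces $\Pi_Ev$ by $e^{-r}\Pi_Ev+(1-e^{-2r})^{1/2}\xi$, where $\xi$ is a standard Gaussian vector in $E$.

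Under each of $\mu_0$, $\mu^N$ and $\mu$, the variable $\Pi_Ev$ is a standard Gaussian vector independent of the other coordinates, and $\cM$ integrates it out. Let $\mathsf N\ge0$ be the Ornstein--Uhlenbeck operator in this variable. Its eigenvalues are $0,1,2,\dots$, and $\cM$ projects onto its kernel. We put $\cD=\psi(\mathsf N)$. Since $\psi(j)\le j\psi(1)$ for integers $j\ge0$, in both cases
\begin{equation}\label{eq:D}
\cD G\in L^2(\mu),\qquad \cM\cD G=0\qquad(G\in\cC).
\end{equation}

\subsection{Well-posedness and invariance}\label{sec:wp}

For a stationary process $Z$ with marginal $\nu$ and for $f\in L^\infty(\nu)$, define $f_t$ by
\begin{equation}\label{eq:ft}
\nu(f_tg)=\E[f(Z_0)g(Z_t)],\qquad g\in L^1(\nu).
\end{equation}
Thus $f_t(Z_t)=\E[f(Z_0)|Z_t]$ and $\|f_t\|_\infty\le\|f\|_\infty$.

\begin{lemma}\label{lem:poisson}
Let $\Phi_t$ be a measurable flow preserving a probability measure $\nu$ on $\cX$, and let $\mathsf L$ be the generator of the unitary group $g\mapsto g\circ\Phi_t$ on $L^2(\nu)$. Let $\mathsf K$ be a $\nu$-reversible Markov kernel. Follow the flow, and apply $\mathsf K$ at the times of a Poisson process of rate $\lambda$. With initial law $\nu$ this process is stationary, its semigroup on $L^2(\nu)$ has generator $\mathsf L-\lambda(I-\mathsf K)$, and
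\begin{equation}\label{eq:poisson-energy}
2\lambda\int_0^\infty\nu\bigl(f_t\,(I-\mathsf K)f_t\bigr)\dd t\le\nu(f^2).
\end{equation}
\end{lemma}

\begin{proof}
Given the Poisson times, every step preserves $\nu$. The process is therefore defined for almost every initial state, and it is a stationary Markov process. Expansion in the number of jumps gives the Dyson series for the bounded perturbation $\mathsf L-\lambda(I-\mathsf K)$. The functions $f_t$ evolve by the adjoint semigroup. As $\mathsf L$ is skew-adjoint,
\[
\frac{\mathrm d}{\mathrm dt}\nu(f_t^2)=-2\lambda\,\nu\bigl(f_t(I-\mathsf K)f_t\bigr)
\]
for $f\in D(\mathsf L)$. Integrate in time and use the density of $D(\mathsf L)$.
\end{proof}

In case (S) we use the following theorem. \emph{There is a measurable flow $\Phi_t$, $t\in\R$, defined $\mu$-almost everywhere, which preserves $\mu$ and whose trajectories solve \eqref{eq:nls} in the sense of distributions.} It is due to Bourgain for $d=1$ \cite{B94} and for $d=2$, $n=4$ \cite{B96}, and to Deng, Nahmod and Yue for $d=2$ and every $n$ \cite[Theorem~1.3]{DNY}. The mass term in \eqref{eq:nls} only multiplies their solutions by $e^{-it}$. By the equation and the chain rule, $\cC\subset D(\mathsf L)$ and $\mathsf L=L$ on $\cC$. The process of Theorem~\ref{thm:nls} is that of Lemma~\ref{lem:poisson} with $(\nu,\mathsf K,\lambda)=(\mu,\cM,\gamma)$.

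In case (W) we use the expansion of Da Prato and Debussche \cite{DPD} and Bourgain's invariant measure argument \cite{B94}. Let $u^{\rm lin}(t)$ be the first component of $e^{tJQ}Z_0$. Two standard facts are needed; see \cite{OT2,GKO} for $d=2$, the case $d=1$ being elementary. For every polynomial $p$, every $q,T<\infty$ and every $\eps>0$,
\begin{equation}\label{eq:enhanced}
p_N(\Pi_Nu^{\rm lin})\longrightarrow\wick{p(u^{\rm lin})}\quad\text{in }L^q\bigl(\mu_0;L^q(0,T;W^{-\eps,\infty})\bigr).
\end{equation}
For all sufficiently small $\eps>0$ and all $j<n$,
\begin{equation}\label{eq:product}
\|\phi\,w_1\cdots w_j\|_{H^{-\eps}}\le C\|\phi\|_{W^{-\eps,\infty}}\prod_{i=1}^j\|w_i\|_{H^{1-\eps}} .
\end{equation}
Fix such an $\eps$. A solution of \eqref{eq:clock} is required to satisfy $u-u^{\rm lin}\in C([0,\infty);H^{1-\eps})$, and its nonlinear term is
\[
\wick{P'(u)}=\sum_{j<n}\frac1{j!}\wick{P^{(j+1)}(u^{\rm lin})}\,(u-u^{\rm lin})^j .
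\]

Let $\pi$ be an independent Poisson process of rate one, and put $S^N_t=S_{\pi(Nt)/N}$. Let $Z^N$ solve \eqref{eq:clock} with the step clock $S^N$ and the nonlinear term $\Pi_NP_N'(\Pi_Nu)$. Between jumps it follows the truncated Hamiltonian flow. This flow is global, preserves $\mu^N$, and has generator $L_0+\{\,\cdot\,,V_N\}$ on $\cC$. Thus $Z^N$ is the process of Lemma~\ref{lem:poisson} with
\begin{equation}\label{eq:approx}
\nu=\mu^N,\qquad \lambda=N,\qquad \mathsf K=\E\,e^{-S_{1/N}\mathsf N}=e^{-\cD/N}.
\end{equation}

\begin{proposition}\label{prop:wp}
In case (W), for $\mu$-almost every initial state, \eqref{eq:clock} almost surely has a unique global solution $Z=(u,v)$. If $Z_0$ has law $\mu$ and is independent of the noise, then $Z$ is stationary. If also $Z_0^N=Z_0$, then $Z_t^N\to Z_t$ in probability in $\cX$ for every $t$.
\end{proposition}

\begin{proof}
Write $\mathfrak n$ for the nonlinear term, and put
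\[
\zeta(t)=(e^{-S_t}-1)\Pi_Ev(0)+\int_0^t\bigl(1-e^{-(S_t-S_s)}\bigr)\Pi_E(Au+\mathfrak n)(s)\dd s+O_{S_t}.
\]
Then \eqref{eq:clock} says that $v(t)-\zeta(t)=v(0)-\int_0^t(Au+\mathfrak n)\dd s$. The system is therefore equivalent to
\begin{equation}\label{eq:volterra}
(u,v-\zeta)(t)=e^{tJQ}Z_0+w(t),\qquad w(t)=\int_0^te^{(t-s)JQ}\bigl(\zeta(s),-\mathfrak n(s)\bigr)\dd s .
\end{equation}
The operators $\Pi_E$ and $\Pi_EA$ are bounded between any two Sobolev spaces, and $e^{tJQ}$ is an isometry of $X_\eps=H^{1-\eps}\times H^{-\eps}$. By \eqref{eq:enhanced} and \eqref{eq:product}, this is a Volterra equation for $w\in C([0,T];X_\eps)$ whose nonlinearity is Lipschitz on bounded sets, with a constant in $L^2(0,T)$. Gronwall's inequality gives uniqueness.

The same formulas hold for $Z^N$. If $Z_0^N$ has law $\mu^N$, then stationarity, \eqref{eq:enhanced} and the uniform $L^2$ bound on $e^{-V_N}$ show that
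\[
\int_0^T\bigl(\|u^N\|_{H^{-1}}^2+\|\mathfrak n^N\|_{H^{-\eps/2}}^2\bigr)\dd t
\]
has bounded expectation. Since $\mu^N\to\mu$ in total variation, these integrals are also bounded in probability when $Z_0^N=Z_0$ has law $\mu$. By \eqref{eq:volterra}, so are the norms of $w^N$ in $C([0,T];X_{\eps/2})$.

Consider the event on which these quantities for the indices $N$ and $M$, and the $L^2(0,T;W^{-\eps/2,\infty})$ norms of the Wick polynomials involved, are at most $R$. There \eqref{eq:product} gives
\[
\|w^N(t)-w^M(t)\|_{X_\eps}^2\le C_{R,T}\int_0^t\|w^N-w^M\|_{X_\eps}^2\dd s+r_{N,M}.
\]
The remainder $r_{N,M}$ has three sources, and each tends to zero in probability. The Wick polynomials converge by \eqref{eq:enhanced}. The projection errors gain a factor $\min(N,M)^{-\eps/2}$ from the extra regularity. Finally, almost surely $S^N$ is locally bounded uniformly in $N$, and $S_t^N\to S_t$ at every continuity point of $S$. Dominated convergence therefore applies to the clock terms in $\zeta$.

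By Gronwall's inequality, $w^N$ is Cauchy in probability in $C([0,T];X_\eps)$, and its limit solves \eqref{eq:volterra}. A fixed $t$ is almost surely a continuity point of $S$, so $Z_t^N\to Z_t$ in probability. Stationarity passes to the limit because $\mu^N\to\mu$ in total variation.
\end{proof}

\section{Dissipation estimates and the limiting Liouville equation}\label{sec:dissipation}

In this section $Z$ is the stationary process with marginal $\mu$, in either case. We fix $f\in L^\infty(\mu)$ and define $f_t$ by \eqref{eq:ft}.

\begin{proposition}\label{prop:energy}
For all $G\in\cC$ and $t\ge0$,
\begin{equation}\label{eq:FP}
\mu(f_tG)-\mu(fG)=\int_0^t\mu\bigl(f_s(LG-\cD G)\bigr)\dd s .
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
\int_0^\infty\|(I-\cM)f_t\|_{L^2(\mu)}^2\dd t<\infty .
\end{equation}
\end{proposition}

\begin{proof}
In case (S) both assertions are contained in Lemma~\ref{lem:poisson}.

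In case (W), define $f_t^N$ by \eqref{eq:ft} for $Z^N$ with initial law $\mu^N$. Proposition~\ref{prop:wp} gives $\mu^N(f_t^Ng)\to\mu(f_tg)$ for bounded continuous $g$. The $f_t^N$ are uniformly bounded and $\mu^N\to\mu$ in total variation. Hence $f_t^N\to f_t$ weakly-$*$ in $L^\infty(\mu)$ for each $t$. By \eqref{eq:approx},
\[
\mu^N(f^N_tG)-\mu^N(fG)=\int_0^t\mu^N\Bigl(f^N_s\bigl(L_0G+\{G,V_N\}-N(I-e^{-\cD/N})G\bigr)\Bigr)\dd s .
\]
The function multiplying $f_s^N$ converges to $LG-\cD G$ in $L^2(\mu_0)$, and the density of $\mu^N$ converges in the same space. This proves \eqref{eq:FP}.

Next, $I-e^{-\cD/N}\ge(1-e^{-\psi(1)/N})(I-\cM)$. So \eqref{eq:poisson-energy} gives
\[
2N(1-e^{-\psi(1)/N})\int_0^\infty\|(I-\cM)f_t^N\|_{L^2(\mu^N)}^2\dd t\le\|f\|_\infty^2 .
\]
The prefactor tends to $2\psi(1)>0$. For each $t$, replacing $\mu^N$ by $\mu$ changes the integrand by $o(1)$. Weak lower semicontinuity and Fatou's lemma yield \eqref{eq:energy}.
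\end{proof}

\begin{definition}\label{def:unobserved}
For $F\in L^\infty(\R\times\cX,\mathrm dt\otimes\mu)$ and $\rho\in C_c^\infty(\R)$, put $F^\rho=\int\rho(t)F(t,\cdot)\dd t$. We call $F$ an \emph{unobserved solution} if, for every $\rho$, we have $\BB\subset\cI(F^\rho)$ and
\begin{equation}\label{eq:liouville}
\mu\bigl(F^\rho LG+F^{\rho'}G\bigr)=0\qquad\text{for all }G\in\cC .
\end{equation}
For such $F$ we write $\cI=\bigcap_\rho\cI(F^\rho)$.
\end{definition}

\begin{lemma}\label{lem:limits}
Put $f_t=0$ for $t<0$. Every sequence $t_j\to\infty$ has a subsequence along which $(t,z)\mapsto f_{t_j+t}(z)$ converges weakly-$*$ in $L^\infty(\R\times\cX)$ to an unobserved solution.
\end{lemma}

\begin{proof}
By \eqref{eq:FP}, $t\mapsto f_t$ is weakly continuous in $L^2(\mu)$ for $t\ge0$, so it has a jointly measurable version. Let $F$ be a weak-$*$ limit along a subsequence. Put $\delta(t)=\|(I-\cM)f_t\|_{L^2(\mu)}$. By \eqref{eq:energy},
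\[
\int|\rho(t)|\,\delta(t_j+t)\dd t\longrightarrow0 .
\]
Hence $\cM F^\rho=F^\rho$, and \eqref{eq:M-invariant} applies. By \eqref{eq:D}, $|\mu(f_t\cD G)|\le\delta(t)\|\cD G\|_{L^2(\mu)}$. Multiply the time derivative of \eqref{eq:FP} by $\rho(t-t_j)$ and integrate. The term containing $\cD$ tends to zero, and \eqref{eq:liouville} remains.
\end{proof}

\section{Time-frequency cutoffs and removal of the Gibbs weight}\label{sec:weight}

After a translation by $a$, equation \eqref{eq:liouville} contains the weight $e^{-V^a}$. Once this weight is removed, the equation becomes polynomial in $a$. We remove it by inserting an approximation of $e^{V^a}$ into the test function.

\subsection{A corrected approximation of the potential}

\begin{lemma}\label{lem:normal-form}
Let $\mathbb A\subset\cT$ be finite. For all large $N$ there is a linear map $\mathsf R_N$ on the real polynomials on $\HH_N$, and there are polynomials $\Psi_N^a$ on $\HH_N$ of degree at most $2n$, $a\in\mathbb A$, with the following properties. Each fixed polynomial in finitely many modes is left unchanged by $\mathsf R_N$ when $N$ is large. For $a\in\mathbb A$, the functions $U=\mathsf R_NV_N^a$ and $\Psi=\Psi_N^a$ satisfy
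\begin{gather}
V^a-\Psi=\cO(N^{-3/4}),\qquad L_0U=\cO(N^{3/4}),\label{eq:nf1}\\
L^a\Psi=(1+V^a-\Psi)\,L_0U+\cO(N^{-1/4}).\label{eq:nf2}
\end{gather}
\end{lemma}

\begin{proof}
In case (W), take $\mathsf R_N=I$ and $\Psi=U=V_N^a$. Then
\[
L_0U=\langle v,\nabla_uV_N(z+a)\rangle+L_0\langle Qa,z\rangle=\cO(1),
\]
because $v$ is a white noise independent of $u$. By antisymmetry and Lemma~\ref{lem:potential}, $\{U,V^a\}=\{U,V^a-V_N^a\}=\cO(N^{-1})$. Together with $V^a-\Psi=\cO(N^{-1})$, this gives \eqref{eq:nf1} and \eqref{eq:nf2}.

We turn to case (S).

\emph{Step 1: time frequencies.} We have $L_0\hat u_k=-i\langle k\rangle^2\hat u_k$. Expanding in monomials in the $\hat u_k$ and their conjugates, we write each polynomial $X$ on $\HH_N$ as a finite sum
\[
X=\sum_{\omega\in\Z}X_\omega,\qquad L_0X_\omega=i\omega X_\omega,\qquad \deg X_\omega\le\deg X .
\]
For an interval $I\subset[0,\infty)$ put $X^I=\sum_{|\omega|\in I}X_\omega$. This is real when $X$ is real.

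The linear flow $e^{-itA}$ preserves $\mu_0$, is orthogonal on $\HH$, and commutes with $J$. Consequently, components with different frequencies are orthogonal for both quadratic forms $\|X\|_2^2$ and $\|\nabla X\|_2^2$. Also, frequencies add under products and under the bracket $\{\cdot,\cdot\}$.

All frequencies of $V_M^a$ satisfy $|\omega|\le nM^2$. If $M=(y/n)^{1/2}<N$, then $(V_N^a)^{(y,\infty)}=(V_N^a-V_M^a)^{(y,\infty)}$ for large $y$. If $M\ge N$, then $(V_N^a)^{(y,\infty)}=0$. Lemma~\ref{lem:potential} therefore gives, uniformly in $N$,
\begin{equation}\label{eq:tail}
\|(V_N^a)^{(y,\infty)}\|_2\le C_\eps\,y^{-1/2+\eps},\qquad y\ge1 .
\end{equation}

\emph{Step 2: choice of the cutoff.} Put $\kappa=N^{5/4}$. The interval $(N^{3/2},2N^{3/2}]$ contains $\lfloor N^{1/4}/2\rfloor$ disjoint intervals of the form $I=(\Lambda-\kappa,\Lambda+\kappa]$. By orthogonality, \eqref{eq:tail} and Lemma~\ref{lem:potential},
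\[
\sum_I\sum_{a\in\mathbb A}\Bigl(N^{3/2}\|(V_N^a)^I\|_2^2+\|\nabla(V_N^a)^I\|_2^2\Bigr)\le C_\eps N^\eps .
\]
Choose the interval with the smallest inner sum, and let $\Lambda$ be its center. Define $\mathsf R_NX=X^{[0,\Lambda]}$. Since $\Lambda\to\infty$, this map eventually fixes any given polynomial.

Fix $a\in\mathbb A$ and put
\[
U=(V_N^a)^{[0,\Lambda]},\qquad R=V_N^a-U,\qquad U'=U^{(\Lambda-\kappa,\Lambda]},\qquad R'=R^{(\Lambda,\Lambda+\kappa]} .
\]
Then
\begin{gather}
R=\cO(N^{-3/4}),\qquad \nabla U,\ \nabla R=\cO(1),\qquad L_0U=\cO(N^{3/4}),\label{eq:UR}\\
U',\ R'=\cO(N^{-7/8}),\qquad \nabla U',\ \nabla R'=\cO(N^{-1/8}).\label{eq:bands}
\end{gather}
The last bound in \eqref{eq:UR} follows by splitting $[1,\Lambda]$ dyadically and using \eqref{eq:tail}. The bounds \eqref{eq:bands} come from the choice of $\Lambda$.

\emph{Step 3: the normal form.} The term that has to be cancelled is
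\[
\Theta=\{U,R\}-R\,L_0U .
\]
It is a polynomial of degree at most $2n$, and $\Theta=\cO(1)$ by \eqref{eq:UR}. Suppose $|\omega|\le\Lambda<|\omega'|$ and $|\omega+\omega'|\le\kappa$. Then $|\omega|>\Lambda-\kappa$ and $|\omega'|\le\Lambda+\kappa$. So only $U'$ and $R'$ contribute to the slow part of $\Theta$. Since $\|L_0U'\|_2\le2N^{3/2}\|U'\|_2$, \eqref{eq:bands} gives
\begin{equation}\label{eq:slow}
\Theta^{[0,\kappa]}=\bigl(\{U',R'\}-R'L_0U'\bigr)^{[0,\kappa]}=\cO(N^{-1/4}).
\end{equation}
Define the real polynomials
\[
Y=-\sum_{|\omega|>\kappa}\frac{\Theta_\omega}{i\omega},\qquad \Psi=U+Y .
\]
Then $Y=\cO(N^{-5/4})$, and $L_0Y=-\Theta+\cO(N^{-1/4})$ by \eqref{eq:slow}. The Hermite expansion of a polynomial of degree at most $2n$ gives $\|Q^{-1/2}\nabla Y\|_2^2\le2n\|Y\|_2^2$. Since $Q\le2N^2$ on $\HH_N$, it follows that $\nabla Y=\cO(N^{-1/4})$.

By Lemma~\ref{lem:potential},
\begin{equation}\label{eq:V-Psi}
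V^a-\Psi=R+(V^a-V_N^a)-Y=R+\cO(N^{-1}),
\end{equation}
which completes \eqref{eq:nf1}. The same lemma and $\{U,U\}=0$ give
\[
\{\Psi,V^a\}=\{U,R\}+\{Y,V_N^a\}+\{\Psi,V^a-V_N^a\}=\{U,R\}+\cO(N^{-1/4}).
\]
Hence
\[
L^a\Psi=L_0U-\Theta+\{U,R\}+\cO(N^{-1/4})=(1+R)L_0U+\cO(N^{-1/4}).
\]
By \eqref{eq:V-Psi} and \eqref{eq:UR}, replacing $R$ by $V^a-\Psi$ costs $\cO(N^{-1/4})$. This proves \eqref{eq:nf2}.
\end{proof}

\subsection{The unweighted equation}

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and put $\varphi_N(s)=\chi(N^{-1/(4n)}s)\,e^s$.

\begin{lemma}\label{lem:weight}
Let $\Psi$ be as in Lemma~\ref{lem:normal-form}, and put $D=V^a-\Psi$. Then both $\varphi_N(\Psi)e^{-V^a}$ and $\varphi_N'(\Psi)e^{-V^a}$ are equal to $1-D+\cO(N^{-3/2})$.
\end{lemma}

\begin{proof}
We have $\|D\|_2\le CN^{-1/2}$. So \eqref{eq:hyper} with $m=2n$ gives
\[
\mu_0(|D|>1)\le C\exp(-cN^{1/(2n)}).
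\]
On the other hand, $|\varphi_N|+|\varphi_N'|\le C\exp(2N^{1/(4n)})$, and $e^{-V^a}$ has all moments. By H\"older's inequality, the contribution of $\{|D|>1\}$ to each expression is smaller than every power of $N^{-1}$.

On $\{|D|\le1\}$, both products are bounded by a constant. They are equal to $e^{-D}$ there unless $|\Psi|>N^{1/(4n)}$. This last event has probability smaller than every power of $N^{-1}$, because $\Psi$ is bounded in each $L^p$. Finally, $|e^{-D}-1+D|\le D^2$ when $|D|\le1$, and $D^2=\cO(N^{-3/2})$.
\end{proof}

\begin{proposition}\label{prop:unweighted}
Let $F$ be an unobserved solution, and let $\mathbb A\subset\cI\cap\cT$ be finite. For all $a\in\mathbb A$, $G\in\cC$ and $\rho\in C_c^\infty(\R)$,
\begin{equation}\label{eq:unweighted}
\lim_{N\to\infty}\E_0\Bigl[F^\rho\bigl(\{G,V_N^a\}+G\,L_0\mathsf R_NV_N^a\bigr)\Bigr]=-\E_0\bigl[F^\rho L_0G+F^{\rho'}G\bigr].
\end{equation}
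\end{proposition}

\begin{proof}
Let $H\in\cC$. Apply \eqref{eq:liouville} to $H(\cdot-a)$, and translate by $a$ using \eqref{eq:CM}. Both $F^\rho$ and $F^{\rho'}$ are unchanged, since $a\in\cI$. We obtain
\[
\E_0\bigl[(F^\rho L^aH+F^{\rho'}H)\,e^{-V^a}\bigr]=0 .
\]
Take $H=G\varphi_N(\Psi)\in\cC$. By the chain rule,
\[
\E_0\bigl[(F^\rho L^aG+F^{\rho'}G)\,\varphi_N(\Psi)e^{-V^a}\bigr]+\E_0\bigl[F^\rho G\,\varphi_N'(\Psi)e^{-V^a}L^a\Psi\bigr]=0 .
\]
In the first term, $\varphi_N(\Psi)e^{-V^a}\to1$ and $\{G,V^a-V_N^a\}\to0$ in every $L^p(\mu_0)$. In the second, Lemmas~\ref{lem:normal-form} and~\ref{lem:weight} give
\begin{align*}
\varphi_N'(\Psi)e^{-V^a}L^a\Psi
&=\bigl(1-D+\cO(N^{-3/2})\bigr)\bigl((1+D)L_0U+\cO(N^{-1/4})\bigr)\\
&=L_0U+\cO(N^{-1/4}),
\end{align*}
because $D^2L_0U=\cO(N^{-3/4})$. This proves \eqref{eq:unweighted}.
\end{proof}

\section{Observability for the Liouville equation}\label{sec:obs}

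Throughout this section $F$ is an unobserved solution.

\subsection{Propagation of invariant directions}

Let $a\in\cI\cap\cT$. The function $s\mapsto V_N^{sa}$ is a polynomial, which we write as
\[
V_N^{sa}=\sum_{j=0}^ns^jV_N^{[j]} .
\]
Apply Proposition~\ref{prop:unweighted} with $\mathbb A=\{0,a,2a,\dots,na\}$. The map $\mathsf R_N$ is linear and is the same for all these points. The expectation on the left of \eqref{eq:unweighted} is thus a polynomial of degree at most $n$ in $s$, and it converges to the same number at $s=0,\dots,n$. By Lagrange interpolation, its nonconstant coefficients tend to zero:
\begin{equation}\label{eq:coeff}
\lim_{N\to\infty}\E_0\Bigl[F^\rho\bigl(\{G,V_N^{[j]}\}+G\,L_0\mathsf R_NV_N^{[j]}\bigr)\Bigr]=0,\qquad1\le j\le n .
\end{equation}
Part (i) of the next lemma is the counterpart for densities of the passage from velocity to displacement in \cite{ZH}.

\begin{lemma}\label{lem:brackets}
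Let $h$ be a trigonometric polynomial.
\begin{enumerate}
\item[(i)] In case (W), if $(0,h)\in\cI$, then $(h,0)\in\cI$.
\item[(ii)] In case (W), if $(h,0)\in\cI$, then $(0,h^{n-1})\in\cI$.
\item[(iii)] In case (S), if $h\in\cI$, then $i|h|^{n-2}h\in\cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that for large $N$ the coefficient $V_N^{[j]}$ equals $\langle\eta,z\rangle$ plus a constant, with a fixed $\eta\in\cT$. Then, for large $N$,
\[
\{G,V_N^{[j]}\}+G\,L_0\mathsf R_NV_N^{[j]}=\partial_{J\eta}G-\langle QJ\eta,z\rangle G .
\]
By \eqref{eq:coeff} and Lemma~\ref{lem:translation}, $J\eta\in\cI$.

For (i), take $a=(0,h)$. Then $V_N^{sa}=V_N+s\langle h,v\rangle$, so $j=1$ gives $\eta=(0,h)$ and $J\eta=(h,0)$.

For (ii) and (iii), take $a=(h,0)$ and $a=h$, respectively, and $j=n-1\ge3$. Let $P^{\rm top}$ be the homogeneous part of $P$ of degree $n$. By Taylor's formula,
\[
V_N^{[n-1]}=\int_{\T^d}\nabla P^{\rm top}(h)\cdot u_N\dd x+\text{const}.
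\]
Hence $J\eta$ is a nonzero real multiple of $(0,h^{n-1})$ in case (W), and $J\eta=-i|h|^{n-2}h$ in case (S).
\end{proof}

\subsection{Saturation}

\begin{theorem}\label{thm:obs}
Under Assumption~\ref{ass:bath}, every unobserved solution is constant.
\end{theorem}

\begin{proof}
It suffices to prove $\cT\subset\cI$. Indeed, each $F^\rho$ is then constant by Lemma~\ref{lem:translation}, so $F$ depends only on $t$. Equation \eqref{eq:liouville} with $G=1$ shows that it does not depend on $t$ either.

\emph{Case (S).} Write $n=2r+2$, and let $K'=\{k:\mathbb Ce_k\subset\cI\}\supset K$. Take $k_1,k_2,k_3\in K'$ and $h=b_1e_{k_1}+b_2e_{k_2}+b_3e_{k_3}$ with $b\in\mathbb C^3$. By Lemma~\ref{lem:brackets}(iii), the real span of the functions $ih^{r+1}\bar h^r$ lies in $\cI$. This span is a complex subspace, as one sees by replacing $h$ with $ih$. It therefore contains the coefficient in $h^{r+1}\bar h^r$ of each monomial in $b,\bar b$. The coefficient of $b_1^r\bar b_1^{\,r-1}\bar b_2b_3$ is $r(r+1)e_{k_1-k_2+k_3}$. Thus $K'$ is invariant under translation by $K-K$, and so $K'=\Z^d$.

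\emph{Case (W).} Let $\mathcal V=\{h\in L^2:(0,h)\in\cI\}$. This is a closed subspace of $L^2$ containing $E$. By Lemma~\ref{lem:brackets}(i), it is enough to show that $\mathcal V$ contains all trigonometric polynomials.

By Lemma~\ref{lem:brackets}(i) and (ii), the space of trigonometric polynomials in $\mathcal V$ is stable under $h\mapsto h^{n-1}$. By polarization, it is stable under products of $n-1$ factors. Let $h_0\in E$ be strictly positive, and let $\mathfrak A$ be the unital algebra generated by the functions $h_0^{n-3}h$, $h\in E$. By induction, $h_0\mathfrak A\subset\mathcal V$. Since $h_0^{n-2}\in\mathfrak A$ and $h_0>0$, the algebra $\mathfrak A$ separates every pair of points separated by $E$. Under Assumption~\ref{ass:bath}(a), the Stone--Weierstrass theorem now gives $\mathcal V=L^2$.

Under Assumption~\ref{ass:bath}(b), take $h_0=2+\cos x$. The polynomials in $h_0^{n-2}$ are dense in the even continuous functions, so $\mathcal V$ contains every even function in $L^2$. To reach the odd functions we use one more coefficient in \eqref{eq:coeff}. Fix $G\in\cC$ and $\rho$. For a trigonometric polynomial $\eta$, put
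\[
\ell_u(\eta)=\E_0\Bigl[F^\rho\bigl(\langle\nabla_vG,\eta\rangle-\langle v,\eta\rangle G\bigr)\Bigm|u\Bigr].
\]
Since $v$ is a white noise independent of $u$, this extends to a bounded linear functional on $L^2$, whose norm is square integrable in $u$. Multiplying $G$ by arbitrary elements of $\cC$ that depend only on $u$, we see from \eqref{eq:criterion} that $\ell_u(\cos mx)=0$ almost surely for each $m\ge0$. So almost surely $\ell_u$ vanishes on all even functions.

Let $h$ be an even trigonometric polynomial. Then $a=(h,0)\in\cI$ by Lemma~\ref{lem:brackets}(i). For this $a$ and $j=n-2\ge2$, the coefficient $V_N^{[j]}$ depends only on $u$, and
\[
\nabla_uV_N^{[n-2]}=\Pi_N\bigl(h^{n-2}(\alpha u_N+\beta)\bigr),
\]
where $\alpha>0$ and $\beta$ depend only on the two leading coefficients of $P$. Because $d=1$, this gradient converges in $L^2(\mu_0;L^2)$ to $h^{n-2}(\alpha u+\beta)$. Recall that $\mathsf R_N=I$, and again multiply $G$ by functions of $u$. Then \eqref{eq:coeff} gives
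\[
\ell_u\bigl(h^{n-2}(\alpha u+\beta)\bigr)=0\quad\text{almost surely}.
\]
Take $h=1+s\cos mx$ with $s=0,\dots,n-2$, extract the coefficient of $s$, and discard the even part. We obtain $\ell_u(u_{\rm odd}\cos mx)=0$ for all $m\ge0$, almost surely, where $u_{\rm odd}$ is the odd part of $u$.

For $x\notin\{0,\pi\}$, the variable $u_{\rm odd}(x)$ is a nondegenerate Gaussian. So almost surely $u_{\rm odd}\ne0$ almost everywhere. If an odd $\phi\in L^2$ is orthogonal to every $u_{\rm odd}\cos mx$, then the even integrable function $\phi u_{\rm odd}$ vanishes, and hence $\phi=0$. These products therefore span a dense subspace of the odd functions, and $\ell_u=0$ almost surely. Taking expectations gives \eqref{eq:criterion} for every direction $(0,\eta)\in\cT$. Lemma~\ref{lem:translation} completes the proof.
\end{proof}

\section{Mixing and ergodicity}\label{sec:mixing}

\subsection{Proof of the main results}

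\begin{proof}[Proof of Theorems~\ref{thm:wave} and~\ref{thm:nls}]
Let $f\in L^\infty(\mu)$ and $G\in\cC$, and put
\[
m(t)=\mu(f_tG)=\E_\mu[f(Z_0)G(Z_t)].
\]
Let $t_j\to\infty$. By Lemma~\ref{lem:limits} and Theorem~\ref{thm:obs}, a subsequence of $f_{t_j+\cdot}$ converges weakly-$*$ to a constant. This constant is $\mu(f)$, since $\mu(f_t)=\mu(f)$ for $t\ge0$. Along the subsequence,
\[
\int\rho(t)\,m(t_j+t)\dd t\longrightarrow\mu(f)\mu(G)\int\rho(t)\dd t,\qquad\rho\in C_c^\infty(\R).
\]
By \eqref{eq:FP}, $m$ is Lipschitz on $[0,\infty)$. Letting $\rho$ approximate the Dirac mass, we get $m(t_j)\to\mu(f)\mu(G)$ along the subsequence. The original sequence was arbitrary, so \eqref{eq:mixing} holds for $f$ and $G$. By stationarity, the correlation is bounded by $\|f\|_{L^2(\mu)}\|G\|_{L^2(\mu)}$, and \eqref{eq:mixing} extends to $L^2(\mu)$ by density.

It remains to check the examples. The first space in Theorem~\ref{thm:wave} satisfies Assumption~\ref{ass:bath}(b). The three functions spanning the second one embed $\T^2$ in $\R^3$, and the first of them is positive. The functions $1,\cos x_i,\sin x_i$ also satisfy (a). In Theorem~\ref{thm:nls}, one can take for $K$ the origin and the standard basis of $\Z^d$.
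\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:return}]
For (i), apply \eqref{eq:mixing} with $g=\mathbf 1_\Gamma$, and approximate the initial density in $L^1(\mu)$ by bounded functions.

For (ii), Birkhoff's theorem for the stationary process shows that the averages converge almost surely and in $L^1$. For bounded $g$, their variance tends to zero by \eqref{eq:mixing}, so the limit is $\mu(g)$. Approximation in $L^1(\mu)$ identifies the limit for general $g$. Now condition on $Z_0$.

For (iii), apply (ii) to a countable convergence-determining family of bounded continuous functions on $\cX$, and take expectations.
\end{proof}

\subsection{A conserved quantity for a single mode}

The next result shows that Theorem~\ref{thm:nls} needs two modes on the circle.

\begin{proposition}\label{prop:one-mode}
In case (S) with $d=1$ and $K=\{k_0\}$, the semigroup has a nonconstant invariant function in $L^2(\mu)$. In particular, $\mu$ is not ergodic.
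\end{proposition}

\begin{proof}
Put $H_N=\sum_{\langle k\rangle\le N}(k-k_0)|\hat u_k|^2$. Its mean under $\mu_0$ converges by symmetry, and $\sum_k(k-k_0)^2\langle k\rangle^{-4}<\infty$. Hence $H_N$ converges in every $L^p(\mu_0)$, and so in $L^2(\mu)$, to a nonconstant function $H$. It does not involve $\hat u_{k_0}$, so $\cM H=H$.

We have $L_0H_N=0$. Also $\{H_N,V_N\}=0$, because $V_N$ is invariant under spatial translations and phase rotations. Since $\nabla H_N=\cO(N^{1/2})$, Lemma~\ref{lem:potential} gives
\[
LH_N=\{H_N,V-V_N\}=\cO(N^{-1/2}).
\]
The generator $\mathsf L$ is closed, so $\mathsf LH=0$. Thus $H$ lies in the kernel of $\mathsf L-\gamma(I-\cM)$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AS} A. A. Agrachev and A. V. Sarychev, Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing, \emph{Comm. Math. Phys.} 265 (2006).

\bibitem{BFL} J. Bajars, J. E. Frank and B. J. Leimkuhler, Weakly coupled heat bath models for Gibbs-like invariant states in nonlinear wave equations, \emph{Nonlinearity} 26 (2013).

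\bibitem{Bog} V. I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.

\bibitem{B94} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, \emph{Comm. Math. Phys.} 166 (1994).

\bibitem{B96} J. Bourgain, Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 176 (1996).

\bibitem{CFL} E. A. Carlen, J. Fr\"ohlich and J. Lebowitz, Exponential relaxation to equilibrium for a one-dimensional focusing non-linear Schr\"odinger equation with noise, \emph{Comm. Math. Phys.} 342 (2016); arXiv:1409.2327.

\bibitem{CXZ} Y. Chen, S. Xiang and Z. Zhang, Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise, arXiv:2604.05911.

\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).

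\bibitem{DPD} G. Da Prato and A. Debussche, Strong solutions to the stochastic quantization equations, \emph{Ann. Probab.} 31 (2003).

\bibitem{DNY} Y. Deng, A. R. Nahmod and H. Yue, Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two, \emph{Ann. of Math.} 200 (2024); arXiv:1910.08492.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).

\bibitem{FFL} J. Fritz, T. Funaki and J. L. Lebowitz, Stationary states of random Hamiltonian systems, \emph{Probab. Theory Related Fields} 99 (1994).

\bibitem{GHHM} N. E. Glatt-Holtz, D. P. Herzog and J. C. Mattingly, Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations, \emph{Ann. PDE} 4 (2018).

\bibitem{GKO} M. Gubinelli, H. Koch and T. Oh, Renormalization of the two-dimensional stochastic nonlinear wave equations, \emph{Trans. Amer. Math. Soc.} 370 (2018).

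\bibitem{HM} M. Hairer and J. C. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006).

\bibitem{Janson} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{LRS} J. L. Lebowitz, H. A. Rose and E. R. Speer, Statistical mechanics of the nonlinear Schr\"odinger equation, \emph{J. Stat. Phys.} 50 (1988).

\bibitem{LL} R. Liu and K. Lu, Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise, arXiv:2608.28459.

\bibitem{LLS} R. Liu, K. Lu and L. Shi, Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise, arXiv:2609.08645.

\bibitem{LO} C. Liverani and S. Olla, Ergodicity in infinite Hamiltonian systems with conservative noise, \emph{Probab. Theory Related Fields} 106 (1996).

\bibitem{OT1} T. Oh and L. Thomann, A pedestrian approach to the invariant Gibbs measures for the 2-$d$ defocusing nonlinear Schr\"odinger equations, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 6 (2018).

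\bibitem{OT2} T. Oh and L. Thomann, Invariant Gibbs measures for the 2-$d$ defocusing nonlinear wave equations, \emph{Ann. Fac. Sci. Toulouse Math.} 29 (2020).

\bibitem{PZZ} X. Peng, J. Zhai and T. Zhang, Ergodicity for 2D Navier--Stokes equations with a degenerate pure jump noise, arXiv:2405.00414.

\bibitem{RBT} L. Rey-Bellet and L. E. Thomas, Low regularity solutions to a gently stochastic nonlinear wave equation in nonequilibrium statistical mechanics, \emph{Stochastic Process. Appl.} 115 (2005).

\bibitem{Simon} B. Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.

\bibitem{T1} L. Tolomeo, Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise, \emph{Comm. Math. Phys.} 377 (2020); arXiv:1811.06294.

\bibitem{T2} L. Tolomeo, Ergodicity for the hyperbolic $P(\Phi)_2$-model, arXiv:2310.02190.

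\bibitem{WT} Y. Wang and L. E. Thomas, Stationary state solutions for a gently stochastic nonlinear wave equation with ultraviolet cutoffs, arXiv:1005.1006.

\bibitem{ZH} J. Zhang and J. Huang, Unique ergodicity for strongly damped stochastic wave equations under finite-rank pure-jump L\'evy forcing, arXiv:2610.09521.

\end{thebibliography}

\end{document}
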